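\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}[thm]{Hypothesis}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Kos}{Kos}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}\newcommand{\cC}{\mathcal C}
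\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}\newcommand{\mm}{\mathfrak m}
\newcommand{\rb}{\overline r}\newcommand{\sib}{\overline\sigma}
\newcommand{\rhob}{\overline\rho}
\newcommand{\BM}{\mathrm{BM}}\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\Fr}{\mathrm{Frob}}

\begin{document}
\title[Locality for $\GL_n$]{On the locality of the mod $p$ Langlands correspondence for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field, $p>3n$, and let $\rhob$ be an irreducible $n$-dimensional mod $p$ representation of $\Gal_F$ which is not isomorphic to its cyclotomic twist. An automorphic globalization $\rb$ of $\rhob$ cuts out an admissible representation $\pi(\rb)$ of $\GL_n(F)$ in the mod $p$ automorphic forms on a definite unitary group. We prove that the set of irreducible constituents of $\pi(\rb)$ is independent of the globalization, over a fixed CM field, under a big image hypothesis and an ordinarity hypothesis at auxiliary $p$-adic places. This applies in particular to $\GL_n(\Q_p)$ for every $n$.

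The proof compares two globalizations in the boundary of a Shimura variety for $U(2n,n)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The mod $p$ local Langlands correspondence should attach to an $n$-dimensional representation $\rhob$ of the Galois group of a $p$-adic field $F$ a smooth representation of $\GL_n(F)$, and this representation should be the one found in the cohomology of arithmetic groups, cf.\ \cite{Br}. For $\GL_2(\Q_p)$, these are theorems of Colmez, \cite{Col}, and Emerton, \cite{Em}. In general one can turn the second requirement into a definition: choose a global representation $\rb$ restricting to $\rhob$, and take its Hecke eigenspace $\pi(\rb)$. The patching construction of \cite{CEGGPS} is of this kind. Using the Lubin--Tate tower, Scholze, \cite{Sch18}, showed for $n=2$ that $\pi(\rb)$ determines $\rhob$. He also stressed the converse problem, which is whether $\rhob$ determines $\pi(\rb)$.

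This is known as the locality problem. Several invariants of $\pi(\rb)$ have been shown to be local, for example the diagram, \cite{DL}, and the $(\varphi,\cO_F^\times)$-module, \cite{BHHMS}, when $n=2$ and $F$ is unramified. For the representation itself, \cite{BHH} reports that even for $n=2$ no example is known with $F\neq\Q_p$. Here we prove locality for the irreducible constituents, in every rank, when $\rhob$ is irreducible. This is the case in which the constituents are expected to be supersingular.

To state the result, fix $n\geq2$ and a prime $p>3n$. Let $E$ be a CM field containing an imaginary quadratic field, with normal closure $\widetilde E$ and maximal totally real subfield $E^+$ of degree $f$. We assume that $E/E^+$ is unramified at all finite places and split above $p$. For each split place $u$ of $E^+$ we fix a place of $E$ above it, also called $u$. We divide the $p$-adic places of $E^+$ into two sets $\Sigma$ and $\Sigma_0$. The set $\Sigma_0$ contains a place $v$ with $E_v=F$, we have $E_w=\Q_p$ for all $w\in\Sigma$, and
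\begin{equation}\label{degree}
f\geq 10n^2d,\qquad\text{where}\quad d=\sum_{u\in\Sigma_0}[E_u:\Q_p].
\end{equation}
Let $\mathfrak n$ be an ideal of $E^+$ supported on a finite set $S$ of split places prime to $p$. For neatness, we assume that $\mathfrak n$ has prime factors of two different residue characteristics.

Let $\mathbf G$ be the unitary group of a totally definite hermitian space of dimension $n$ with a self-dual lattice. Let $K^v\subset \mathbf G(\mathbb A_{E^+,f}^v)$ be the principal congruence subgroup of level $\mathfrak n$ away from $p$, and the pro-$p$ Iwahori subgroup at the $p$-adic places different from $v$. For an irreducible $\rb:\Gal_E\to\GL_n(\overline\F_p)$, put
\[
\pi(\rb)=C^\infty\bigl(\mathbf G(E^+)\backslash \mathbf G(\mathbb A_{E^+,f})/K^v,\overline\F_p\bigr)^{\Sigma\text{-}\mathrm{ord}}[\mm_{\rb}].
\]
Here we take Hida's ordinary part at the places in $\Sigma$, and $\mm_{\rb}$ is the ideal of unramified Hecke operators attached to $\rb$. This is an admissible representation of $G=\GL_n(F)$. We write $\rb_u=\rb|_{\Gal_{E_u}}$, and regard local Galois characters as characters of $E_u^\times$.

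\begin{hyp}\label{hyp}
We have $\pi(\rb)\neq0$, and the following conditions hold.
\begin{enumerate}
\item[(i)] For $u\in\Sigma_0$, the representation $\rb_u$ is irreducible. For $u\in\Sigma_0\cup S$, we have $\Hom(\rb_u,\rb_u(1))=0$.
\item[(ii)] For $w\in\Sigma$, the representation $\rb_w$ has exactly one subrepresentation of each dimension $\leq n$, and its $n$ Jordan--H\"older characters take distinct values at $p$.
\end{enumerate}
\end{hyp}

\begin{thm}\label{main}
Let $\rb$ and $\rb'$ satisfy Hypothesis \ref{hyp}. Assume that $(\rb\times\rb')(\Gal_{\widetilde E})$ contains a conjugate of $\SL_n(\F_p)\times\SL_n(\F_p)$, and that $\zeta_p$ does not lie in the normal closure of the field cut out by $\ad\rb\oplus\ad\rb'$. If
\[
\rb|_{\Gal_F}\cong\rb'|_{\Gal_F},
\]
then the $\GL_n(F)$-representations $\pi(\rb)$ and $\pi(\rb')$ have the same set of irreducible subquotients.
\end{thm}

No relation between $\rb$ and $\rb'$ is assumed at any other place, and there is no minimality or multiplicity one hypothesis. The only conditions on $\rhob=\rb_v$ are that it be irreducible and not isomorphic to $\rhob(1)$. The second condition is automatic if $F/\Q_p$ is unramified, as one sees from determinants. It excludes fields containing $\zeta_p$. One expects $\pi(\rb)$ to be a direct sum of copies of one irreducible representation, and whenever this holds the theorem says that this representation is local.

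\begin{rem}
The theorem does not settle the whole locality problem. It says nothing about multiplicities or extensions, about reducible $\rhob$, or about Banach representations, and it compares globalizations over the same field $E$ only. The global hypotheses are of the kind one arranges when globalizing $\rhob$ as in \cite[Appendix A]{EG}. Note that \eqref{degree} is preserved by totally real extensions in which $p$ splits completely.
\end{rem}

The idea of the proof is as follows. Let $\sib_2$ be a cyclotomic twist of $\rb$ or of $\rb'$. Let $\sib_1$ be an auxiliary eigensystem for $\GL_n/E$ with the same restriction to $\Gal_F$, and let $\sib_3$ be its twisted conjugate dual. Then $\sib=\sib_1\oplus\sib_2\oplus\sib_3$ occurs in the boundary of a Shimura variety for $U(2n,n)$. We take ordinary parts at $v$ for the parabolic with Levi $\GL_n(F)^3$, and let $G$ act through the first factor. On the Galois side, this corresponds to choosing an $n$-dimensional subrepresentation of $\sib_v$. Since $\sib_{1,v}\cong\sib_{2,v}$, the possible choices form a projective line. The boundary contributes the representation attached to $\sib_1$ at the point $0$ of this line, and the one attached to $\sib_2$ at the point $\infty$.

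We choose Taylor--Wiles primes so that the patched space containing this line is irreducible. A depth estimate shows that the constituents of the boundary occur in the middle degree. Conversely, the global Galois action on the middle degree cohomology forces each of its constituents to occur in the boundary at \emph{both} $0$ and $\infty$. So the two contributions have the same constituents, and the one at $0$ does not involve $\sib_2$.

Several ingredients come from earlier work. We patch with ultrafilters as in \cite[\S\S8--9]{Sch18}. The use of the boundary together with vanishing theorems follows \cite{HLTT,Sch15,ACC}, and the depth estimate is a form of the lemma of Calegari--Geraghty, \cite{CG}, as extended in \cite{GN}. Pan, \cite{Pan}, used Pa\v sk\=unas' theory to patch at reducible representations. The weights of a torus acting on an Eisenstein deformation ring appear in the description of the completed homology of modular curves in \cite{JNW}. Proposition \ref{TW} resembles Smith's control of Cassels--Tate pairings in twist families, \cite{Smi}.

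Throughout, $\cO$ is the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$. We write $\epsilon$ for the cyclotomic character, $c$ for complex conjugation, and $\cM^\vee$ for the Pontryagin dual of a compact module $\cM$. We put
\[
N=3n,\qquad t=n|\Sigma|,\qquad D=2n^2f,\qquad q_0=\tfrac12 n(n-1)f.
\]

\section{Two lemmas from algebra}

The first lemma says that a graded module cannot have too many consecutive pieces of large depth. Koszul complexes are used in the same way in the study of modules of covariants, cf.\ \cite{VdB}.

\begin{lem}\label{window}
Let $A=\bigoplus_{j\in\Z}A_j$ be a noetherian graded ring with $A_0$ local, such that $I=\sum_{j\neq0}A_jA_{-j}$ is a proper ideal of $A_0$. Assume that the ideal generated by all $A_j$, $j\ne0$, is generated by $e^+\geq2$ elements of degree $1$ or $2$ and $e^-\geq2$ elements of degree $-1$ or $-2$. Let $s$ be the sum of the absolute values of these degrees.

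Let $\Phi$ be a graded $A$-module, and let $y=(y_1,\dots,y_\kappa)$ be a sequence in $I$ with $\kappa>\max(e^+,e^-)$. Assume that the Koszul homology $H_i(y;\Phi_j)$ vanishes for all $i>0$ and all $j$ in an interval $[a,a+s]$. Then $\Phi_m=I\Phi_m$ for some $m\in[a,a+s]$.
\end{lem}

\begin{proof}
Let $x^+$ and $x^-$ be the generators of positive and negative degree, and let $A_+$ be the ideal generated by all elements of positive degree. Then $A_+=(x^+)+(x^-)A_+$, so $A_+=(x^+)$ by the graded Nakayama lemma. Thus $I\subset(x^+)$, and likewise $I\subset(x^-)$.

Let $m$ be $a$ plus the sum of the degrees of the $x^+_i$. For $j\in\{m,m+1\}$, let $C$ be the degree $j$ part of $\Kos(x^+;\Phi)$. Its terms are sums of $\Phi_i$ with $i\in[a,a+s]$, and its homology is killed by $I$. By assumption $\Kos(y;C)\simeq C/yC$, which lives in homological degrees $\leq e^+$. If $H_q(C)$ were the top nonzero homology of $C$, then $H_{q+\kappa}(\Kos(y;C))=H_q(C)\ne0$, a contradiction. So $C$ is exact, and $\Phi_j=A_1\Phi_{j-1}+A_2\Phi_{j-2}$. Using $x^-$, we get $\Phi_j=A_{-1}\Phi_{j+1}+A_{-2}\Phi_{j+2}$ for $j\in\{m-2,m-1\}$.

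Start from $\Phi_m$ and substitute these identities four times. All indices stay in the set $\{m-2,\dots,m+1\}$, so in each resulting term some index is repeated. The product of the coefficients between the two occurrences lies in $I$.
\end{proof}

The second lemma is a variant of results of Boston--Lenstra--Ribet, \cite{BLR}, and Nekov\'a\v r, \cite{Nek}. Let $V=(\bigwedge^n)^{\boxtimes f}$, a minuscule representation of $\GL_N^f$, and let $\mathcal G\subset\GL(V)$ be the image of $\GL_N^f$.

\begin{lem}\label{typic}
Let $C$ be an artinian local $\Q$-algebra, $\Gamma$ a group, and $\theta:\Gamma\to\mathcal G(C)$ a homomorphism. Assume that the Zariski closure of its residual image contains $\mathcal G^{\mathrm{der}}$. Let $W$ be a $C[\Gamma]$-module, finite over $C$, on which each $\gamma\in\Gamma$ is killed by the characteristic polynomial of $\theta(\gamma)$. Then the kernel of $C[\Gamma]\to\End(V)\otimes C$ kills $W$.
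\end{lem}

\begin{proof}
Choose a coefficient field $\Omega\subset C$. After extending scalars, it is algebraically closed. Let $H$ be the Zariski closure of $\Gamma$ in the $\Omega$-group $\mathcal G(C)\times\mathrm{Aut}_C(W)$. The polynomial relation holds on $H$, so the kernel $H_u$ of $H\to\mathcal G(\Omega)$ is unipotent. Write $H=H_0\ltimes H_u$. After conjugating $\theta$, the group $H_0$ maps to $\mathcal G(C)$ as a constant subgroup, which lies between $\mathcal G^{\mathrm{der}}$ and $\mathcal G$.

The relation shows that every character of the diagonal subgroup of $H_0$ occurring in $W$ occurs in $V$. As $V$ is minuscule, $W=V\otimes_\Omega W_0$ as an $H_0$-module, for a $C$-module $W_0$. Consider the $H_0$-equivariant linear map
\[
\mathrm{Lie}\,H_u\to\End(V)\otimes\End(W_0),\qquad X\mapsto X_W-X_V\otimes1 .
\]
Let $X$ have weight zero. Applying the relation to $g\exp X$, with $g\in H_0$ diagonal with distinct eigenvalues on $V$, we see that $X$ acts on each weight space of $W$ by the same element of $C$ as on the corresponding weight space of $V\otimes C$. So the map kills the zero weight space. Every nonzero subrepresentation of the target has the weight zero, since its weights lie in the root lattice. Hence the map vanishes, and $H$ acts on $W$ through $\mathcal G(C)$.
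\end{proof}

\section{Deformation rings}

From now on, $\rb$ and $\rb'$ are as in Theorem \ref{main}. Let $E_1$ be the normal closure of the field cut out by $\rb$, $\rb'$ and $\zeta_p$. Fix $g_0\in\Gal(E_1/\Q)$ which moves $\zeta_p$ and is trivial on the normal closure of the field cut out by $\ad\rb\oplus\ad\rb'$. Call a rational prime \emph{scalar} if it is prime to $2\mathfrak n$ and unramified in $E_1$, with Frobenius conjugate to $g_0$. A scalar prime splits completely in $E$ and is not $1$ mod $p$, and all Frobenius elements above it are scalar in $\rb$ and $\rb'$. Fix a scalar prime $\ell$.

Let $k_0$ be a finite field containing the eigenvalues of all elements in the images of $\rb$ and $\rb'$. We also require it to contain all eigenvalues of the $U_p$-operators on the ordinary parts, for all standard parabolics, of the mod $p$ completed cohomology of $\GL_n/E$ and of $\mathbf G$ in tame level $\mathfrak n$. There are finitely many of these, as they occur at pro-$p$ Iwahori level.

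\begin{lem}\label{chi}
Let $\nu$ be a sufficiently large prime, and $\zeta\in\overline\F_p^\times$ of order $\nu$. There are a nonempty finite set $S_\chi$ of places of $E^+$, lying above distinct scalar primes different from $\ell$, and a character $\chi:\Gal_E\to\langle\zeta\rangle$ unramified outside $S_\chi$, with the following properties.
\begin{enumerate}
\item[(i)] The pair $(\chi,\chi^c)(\Fr_u)$ is $(1,\zeta)$ for $u=v$. It is $(\zeta,\zeta^{4n})$ for all other $u\mid p\ell$ and all $u\in S$.
\item[(ii)] For $u\in S_\chi$ and $0<\max(|i|,|j|)\leq N$, the character $\chi^i(\chi^c)^j$ is ramified at $u$.
\end{enumerate}
\end{lem}

\begin{proof}
The classes in $E^\times/E^{\times\nu}$ with trivial valuation outside $p\ell$ and $S$ form a group whose rank is bounded independently of $\nu$. By Chebotarev, there are two disjoint sets of places as in the statement, of bounded size, each of which detects all of these classes. Let $S_\chi$ be their union. By Poitou--Tate duality, the characters satisfying (i) form a nonempty affine space over $\F_\nu$, and it surjects onto the pairs of inertial characters at any one $u\in S_\chi$. Condition (ii) removes a bounded number of hyperplanes.
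\end{proof}

We fix such a $\chi$ with $\nu$ large, in particular prime to $p\,|k_0^\times|\,[E_1:\Q]$. Let $E_2/E_1$ be cut out by the $2f$ conjugates of $\chi$. By (ii), these identify $\Theta=\Gal(E_2/E_1)$ with $\langle\zeta\rangle^{2f}$. Put
\[
\sib_1=\rb(-n)\otimes\chi,\qquad \sib_2=\rb(-n)\ \text{ or }\ \rb'(-n),\qquad \sib_3=\sib_1^{c\vee}(1-N)=\rb(-n)\otimes(\chi^c)^{-1},
\]
and $\sib=\sib_1\oplus\sib_2\oplus\sib_3$. We treat the two choices of $\sib_2$ simultaneously. By a \emph{polarization} of an $N$-dimensional representation $\sigma$ we mean a symmetric perfect pairing $\sigma\times\sigma^c\to\epsilon^{1-N}$. The representation $\sib$ has one, by \cite{BC11}, and it is preserved by the torus $\Gm=\{\diag(z,1,z^{-1})\}$.

The polarization makes $\fg=\ad\sib$ into a $\Gal_{E^+}$-module, cf.\ \cite[\S2.1]{CHT}, and $\Gm$ gives a grading $\fg=\bigoplus_{j=-2}^2\fg_j$. Here $\fg_1$ is induced from $\Hom(\sib_2,\sib_1)$ and $\fg_2=\Hom(\sib_3,\sib_1)$. Each complex conjugation has fixed spaces of dimension $n^2$ on $\fg_{\pm1}$ and $n(n-1)/2$ on $\fg_{\pm2}$. The module $\fg_{\pm2}$ is the sum of its scalar part, on which complex conjugations act by $-1$, and its traceless part. The module $\fg_{\pm1}$ also splits into a scalar and a traceless part if $\sib_2=\rb(-n)$, and is irreducible otherwise.

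We call the irreducible summands $M$ of $\bigoplus_{j\neq0}\fg_j$ the \emph{pieces}. The modules $M$ and $M^\vee(1)$ are absolutely irreducible, even over $E^+(\zeta_p)$. Comparing dimensions and the actions of $\Theta$ shows that they are pairwise nonisomorphic, and $\Theta$ has no invariants in them. We will use the following consequence of inflation-restriction and semisimplicity.

\begin{itemize}
\item[$(\ast)$] Let $E'\subset E_1$. Let $M_i$ be pairwise nonisomorphic absolutely irreducible $k[\Gal(E_2/E')]$-modules with $M_i^\Theta=0$, and let $H_i\subset H^1(E',M_i)$ be finite-dimensional. Then the image of $\Gal_{E_2}\to\bigoplus_i\Hom_k(H_i,M_i)$ spans the target over $k$.
\end{itemize}

\subsection*{Flags}
Write $\Sigma=\Sigma^+\sqcup\Sigma^-$, where the cardinalities differ by at most one. By \eqref{degree}, $|\Sigma^\pm|\geq4n^2d$. For $w\in\Sigma$, let $\psi_{a,1},\dots,\psi_{a,n}$ be the characters in $\sib_{a,w}$, starting with the socle. For $w\in\Sigma^+$ we give $\sib_w$ the flag with graded pieces
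\[
\psi_{1,1}\oplus\psi_{2,1},\quad\psi_{3,1},\quad\psi_{1,2}\oplus\psi_{2,2},\quad\psi_{3,2},\quad\dots,\quad\psi_{1,n}\oplus\psi_{2,n},\quad\psi_{3,n}.
\]
For $w\in\Sigma^-$ we do the same with the roles of $\sib_1$ and $\sib_3$ exchanged. For $u\in\Sigma_0$ we take the flag with graded pieces $\sib_1,\sib_2,\sib_3$. Let $Q_u\subset\GL_N$ be the parabolic of this type, and $\fq_u\subset\fg$ the stabilizer of the flag.

Call a stable flag of type $Q_u$ in $\sib_u$ \emph{admissible} if the determinants of its graded pieces take the same values at $p$ as for the chosen flag. These values, taken modulo $k_0^\times$, record the powers of $\zeta$ involved. Hence the chosen flag is the only admissible one for $u\neq v$. At $v$, the admissible flags form a projective line, given by the choice of an irreducible subrepresentation of $\sib_{1,v}\oplus\sib_{2,v}$. Its $\Gm$-fixed points are $0=\sib_{1,v}$ and $\infty=\sib_{2,v}$.

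\subsection*{Deformations}
Since $p$ is odd, the matrix units of the three diagonal blocks of $\sib$ lift to matrix units in $\cO[[\Gal_E]]$, compatibly with the anti-involution defined by the polarization, cf.\ \cite[\S1.8]{BC09}. Call a polarized lift of $\sib$ \emph{adapted} if the matrix units and the pairing are the standard ones. Every polarized lift is equivalent to an adapted one, which is unique up to $\Gm$.

A \emph{Taylor--Wiles place} of level $m$ is a split place $u$, not above $p\ell$ and outside $S\cup S_\chi$, of norm $1$ mod $p^m$, such that $\sib(\Fr_u)$ has distinct eigenvalues for both choices of $\sib_2$. Let $T$ be a finite set of these. Let $R_T$ represent the adapted lifts which are unramified outside $p$ and $S\cup S_\chi\cup T$, and to which the flags at $\Sigma$ lift. The lifted flags are unique.

The group $\Gm$ acts on $R_T$. The ring of invariants is topologically generated by products of matrix entries along closed cycles of blocks, because the polarization identifies the entries of the two blocks of $\fg_1$, and those of $\fg_{-1}$. Such a product is the trace of a product of matrix units and group elements. So \emph{the invariants are topologically generated by traces}. Moreover, a polarized representation over $\overline\Q_p$ whose trace lifts that of $\sib$ is isomorphic to an adapted lift over $\overline\Z_p$. Indeed, in an adapted basis, the cycles through more than one block are topologically nilpotent, so one can rescale by $\Gm$ to make all off-diagonal blocks vanish residually.

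There are $t$ two-dimensional graded pieces at the places in $\Sigma$. For the $j$-th one, let $b_j^\pm\in R_T$, of degree $\pm1$, be the two extension parameters. Thus $b_j^+=0$ and $b_j^-=0$ are the loci where one or the other residual character lifts to a subrepresentation, and $b_j^+b_j^-$ generates the reducibility ideal.

Let $R^\loc$ be the completed tensor product of the miniversal deformation rings of the $\sib_u$, $u\in\Sigma_0$. As $\Gm$ is linearly reductive, we can choose it with a $\Gm$-action and an equivariant classifying map to $R_T$.

Let $\mathcal L$ be the Selmer structure on $\fg$ which is zero at $\Sigma_0$, is $H^1(E_w,\fq_w)$ at $w\in\Sigma$, and imposes no condition at $S\cup S_\chi\cup T$. It is compatible with the decomposition into pieces. We write $\Sel(M)$ for the Selmer group and $\Sel^\perp(M)\subset H^1(E^+,M^\vee(1))$ for the dual Selmer group. For each $w\in\Sigma$ we also use the variant $\mathcal L^w$ in which the $2n$ parameters $b_j^\pm$ at $w$ are required to vanish.

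The local deformation problems at $\Sigma\cup S\cup S_\chi$ are formally smooth, as the relevant $H^2$ vanish. At $T$, the only local relations have the form $(1+y)^{p^{m'}}=1$ with $m'\geq m$. Obstruction theory, cf.\ \cite{Bo} or \cite[\S2.2]{CHT}, therefore gives an equivariant presentation
\begin{equation}\label{pres}
R_T=R^\loc[[\Sel(\fg)^\vee]]/(f_\xi,\ \text{the relations at }T),
\end{equation}
where $\xi$ runs through a homogeneous basis of $\Sel^\perp(\fg)$. Modulo the maximal ideal of $R^\loc$, the series $f_\xi$ has no linear term, and its quadratic term is the cup product paired with $\xi$ under Poitou--Tate duality. The same holds for the variants $\mathcal L^w$.

For a piece $M$, the groups $\Sel(M)$ and $\Sel^\perp(M)$ do not depend on $T$, since $M$ has no local cohomology there. Suppose that $M$ has positive degree. In each block of $\fg$, the space $\fq_w$ consists of the upper triangular or of the strictly upper triangular matrices. One reads off that $\dim(\fq_w\cap M)-\dim M^{c=1}$ is $0$ for $w\in\Sigma^-$, and is a number $\mu_M\in\{1,n-1,n\}$ for $w\in\Sigma^+$. Passing to $\mathcal L^w$ lowers one of these terms by at most $\mu_M$. Also $\dim M^{c=1}\leq n^2$ and $\sum_{u\in\Sigma_0}h^0(E_u,M)\leq1$. Negative degrees are symmetric. So for all our Selmer structures, the Greenberg--Wiles formula gives
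\begin{equation}\label{excess}
\dim\Sel(M)-\dim\Sel^\perp(M)\geq\min|\Sigma^\pm|-n^2d-2\geq3.
\end{equation}

Taylor--Wiles places cannot kill the groups $\Sel^\perp(M)$. We use them instead to make the corresponding equations generic. Let $Z_T$ be the space of homomorphisms $\alpha:\Gal_E\to k$ which are unramified outside $T$ and trivial at all places above $p$ and $S\cup S_\chi$. Twisting $\sib_1$ by $\alpha$ and $\sib_3$ by $-\alpha^c$ embeds $Z_T$ into $\Sel(\fg_0)$. For $x\in\Sel(M)$ and $\xi\in\Sel^\perp(M)$, the coefficient of $f_\xi$ on $(\alpha,x)$ is the Poitou--Tate pairing $\beta_\alpha(x,\xi)=\langle\alpha\cup x,\xi\rangle$. If $x$ and $\xi$ belong to different pieces, this coefficient is zero.

\begin{prop}\label{TW}
There are sets $T_m$ of Taylor--Wiles places of level $m$, of cardinality independent of $m$, with the following properties for both choices of $\sib_2$, and for $\mathcal L$ and all $\mathcal L^w$.
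\begin{enumerate}
\item[(i)] We have $\Sel^\perp(\fg_0)=0$, and $\cO_E^\times\otimes\F_p$ injects into $\prod_{u\in T_m}k(u)^\times\otimes\F_p$.
\item[(ii)] The map $\beta:Z_{T_m}\to\bigoplus_M(\Sel(M)\otimes\Sel^\perp(M))^\vee$ is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
Both properties persist when places are added. Call $g\in\Gal_E$ regular if $\sib(g)$ has distinct eigenvalues for both choices of $\sib_2$. If $E'/E$ is solvable of degree prime to $\nu$, then the image of $\Gal_{E'}$ under $(\rb,\rb',\chi,\chi^c)$ contains $\SL_n(\F_p)^2\times\langle\zeta\rangle^2$. So $\Gal_{E'}$ contains regular elements.

For (i), it suffices to detect at a Taylor--Wiles place any given nonzero class $\xi$ in $H^1(E,\ad\rb(1))$ or $H^1(E,\ad\rb'(1))$. Let $E''/E$ be cut out by $\rb,\rb',\chi,\chi^c$ and $\zeta_{p^m}$. A lift of $g_0$ is central in $\Gal(E''/E)$ and acts on the coefficients by a nontrivial scalar. So $\xi$ is nonzero on $\Gal_{E''}$, and its values there span a submodule containing the scalars or the traceless matrices. Both have nonzero image in the coinvariants of a regular $g\in\Gal_{E(\zeta_{p^m})}$. Hence a place with Frobenius $hg$ detects $\xi$, for a suitable $h\in\Gal_{E''}$.

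For (ii), let $\theta=\sum_ix_i\otimes\xi_i$ be a nonzero element of $\bigoplus_M\Sel(M)\otimes\Sel^\perp(M)$. It suffices to find a Taylor--Wiles place $u$ and $\alpha\in Z_{\{u\}}$ with $\beta_\alpha(\theta)\neq0$. Let $e$ be the adjoint action of $\diag(1,0,0)$ on $\fg$, and consider the cocycle
\[
\gamma=\sum_i ex_i\cup\xi_i\in Z^2(\Gal_E,k(1)).
\]
It is locally trivial everywhere, since $e$ preserves the local conditions. So $\gamma=d\eta$ for a cochain $\eta$. Let $S'$ be a finite set containing the places above $p$ and $S\cup S_\chi$, outside which $\eta$ is unramified. Let $E'$ be generated over $E(\zeta_{p^m})$ by the $p$-th roots of the classes in $H^1(\Gal_{E,S'},\mu_p)$.

Suppose that $g=\Fr_u$ is regular and lies in $\Gal_{E'}$. By Poitou--Tate duality there is an $\alpha$ which is ramified exactly at $u$ and trivial at $S'$. On $\Gal_{E_u}$ we have $x_i=dm_i$, where $m_i=(g-1)^{-1}x_i(g)$. In Tate's formula for the pairing only the place $u$ contributes, and it gives
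\[
\beta_\alpha(\theta)=\pm\,\mathrm{inv}_u\Bigl(\alpha\cup\bigl(\eta-\sum_i em_i\cup\xi_i\bigr)\Bigr).
\]
The second factor is an unramified homomorphism. So $\beta_\alpha(\theta)\neq0$ if and only if
\[
\phi(g):=\eta(g)-\sum_i\langle em_i,\xi_i(g)\rangle\neq0.
\]

Now replace $g$ by $g[h,h']$, with $h,h'\in\Gal_{E_2}$. This element still lies in $\Gal_{E'}$, as $E'E_2/E_2$ is abelian. The values of $\sib$, $x_i$ and $\xi_i$ are unchanged, while $\phi$ changes by $\pm(\gamma(h,h')-\gamma(h',h))$. This difference is the value at $(h,h')$ of an alternating form on
\[
\bigoplus_M\Hom(\Sel(M),M)\oplus\bigoplus_M\Hom(\Sel^\perp(M),M^\vee(1)).
\]
The form is nonzero, because $\theta\neq0$ and $e$ is nonzero on each piece. By $(\ast)$, it is nonzero for some $h,h'$. So we can arrange that $\phi(g)\neq0$, and Chebotarev provides $u$.
\end{proof}

\section{Patching: The Galois side}

Fix the sets $T_m$, of common cardinality $q$, and a nonprincipal ultrafilter $\mathfrak F$ on the integers $m\geq1$. Identify the power series rings in \eqref{pres} for varying $m$, compatibly with the maps $\beta$. Along $\mathfrak F$, the $f_\xi$ converge and the relations at $T_m$ tend to zero. We obtain a ring
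\[
R=R^\loc[[\Sel(\fg)^\vee]]/(f_\xi)
\]
such that, for each $i$, $R/\mm^i=R_{T_m}/\mm^i$ for $\mathfrak F$-almost all $m$. It carries an adapted representation $\sigma$ of $\prod_m\Gal_E$. Put $\Gamma=\prod_m\Gal_{\widetilde E}$. As $\tau$ runs through a CM type, the conjugates $\sigma^\tau$ give a map $\Gamma\to\GL_N^f(R)$, and hence an action of $\Gamma$ on $V\otimes R$. The weights of $\Gm$ on $V$ are exactly the integers in $[-nf,nf]$.

Let $\Fl\to\Spec R^\loc$ be the projective scheme of stable flags at the places in $\Sigma_0$ with admissible reduction. Taking graded pieces maps $\Fl$ to the product $X$ of the universal deformation spaces of the $\sib_{a,u}$, for $a=1,2,3$ and $u\in\Sigma_0$. By Hypothesis \ref{hyp}(i), $X$ is formally smooth, and so is $\Fl\to X$ at closed points. As $p\nmid n$, we have $X=X'\widehat\times X^{\mathrm{ur}}$, where $X^{\mathrm{ur}}$ parametrizes unramified twists and $X'$ is defined by fixing the determinants at a uniformizer. For a regular weight $\lambda$, the crystalline locus in $X$ is $X'(\lambda)\widehat\times X^{\mathrm{ur}}$. By \cite{Kis}, $X'(\lambda)$ is empty or $\cO$-flat of dimension
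\[
x=1+\tfrac32n(n-1)d.
\]
Let $Y=\Spec R\times_{\Spec R^\loc}\Fl$. Let $Y(\lambda)\subset Y$ be the preimage of $X'(\lambda)$, and let $Y_0$ be the fibre over the closed point of $X'$.

Fix $g_v\in\Gal_F$ corresponding to $p\in F^\times$. Let $U_v$ be the determinant of $g_v$ on the first step of the flag at $v$, a function on $\Fl$. Let $R^\loc[U_v]\subset\Gamma(\Fl,\cO)$ be the $R^\loc$-subalgebra it generates, and put
\[
\widehat A=R\otimes_{R^\loc}R^\loc[U_v].
\]
Then $Y\to\Spec\widehat A$ is projective and surjective. The sum $A=\bigoplus_j A_j$ of the weight spaces of $\widehat A$ is of finite type over the complete noetherian local ring $B=A_0$, and has completion $\widehat A$. Let $I=\sum_{j\neq0}A_jA_{-j}\subset B$.

For $z\in\{0,\infty\}$ and $j\neq0$, let $\fq_u$ be defined using the flag $z$ at $v$, and put
\[
e_j(z)=\sum_{u\mid p}[E_u:\Q_p]\bigl(\dim(\fq_u\cap\fg_j)-\dim\fg_j^{c=1}\bigr),\qquad e^\pm(z)=e_{\pm1}(z)+e_{\pm2}(z).
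\]
A place in $\Sigma^\pm$ contributes $n$ to each of $e_{\pm1}$ and $e_{\pm2}$, and nothing to the other two. It follows that
\begin{equation}\label{numbers}
e_1+e_{-1}=t,\qquad e_2+e_{-2}=nf,\qquad |e^\pm-t|\leq3n^2d.
\end{equation}
Finally, put $\delta=1+Nq+N|\Sigma|+t$.

\begin{prop}\label{geom}
\begin{enumerate}
\item[(i)] The scheme $Y_0$ is integral and Cohen--Macaulay, of dimension $\delta+1-x$.
\item[(ii)] Its $\Gm$-fixed locus has two irreducible components $Z_0$ and $Z_\infty$. The conormal space of $Z_z$ at its generic point has dimension $e_j(z)$ in degree $j$. At this point, the first two graded pieces at $v$ differ by a transcendental unramified twist.
\item[(iii)] Outside a closed subset of $Y_0$ of codimension $\geq3$, the $\Gamma$-representations $V$ and $\ad^0\sigma^\tau$ are absolutely irreducible, and the $\ad^0\sigma^\tau$ are pairwise nonisomorphic.
\item[(iv)] For each $j$, the locus $b_j^+=b_j^-=0$ has codimension $2$ in $Y_0$.
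\end{enumerate}
\end{prop}

\begin{proof}
(i) The completed local ring of $Y_0$ at a closed point is a quotient of a regular ring by the $f_\xi$. Choose a subspace of $Z_{T_m}$ on which $\beta$ is bijective. Its coordinates are the entries of matrices $\mathsf A_M$ with $\dim\Sel^\perp(M)$ rows and $\dim\Sel(M)$ columns. Let $\mathsf x_M$ be the vector of coordinates on $\Sel(M)$. Setting all other variables to zero, including those from $\Fl$, we obtain
\[
\mathfrak Z=\Spec k[[\mathsf A_M,\mathsf x_M]]/(f_\xi),
\]
up to a finite extension of $k$. By Proposition \ref{TW}(i), all $f_\xi$ have nonzero degree, so each of their monomials involves some $\mathsf x_M$. Give the entries of $\mathsf A_M$ order $1$ and those of $\mathsf x_M$ order $2$. Then the initial forms of the $f_\xi$ are the entries of the vectors $\mathsf A_M\mathsf x_M$.

The scheme $\{\mathsf A_M\mathsf x_M=0\}$ is a vector bundle over $\{\mathsf x_M\neq0\}$ away from the locus $\mathsf x_M=0$. By \eqref{excess}, this locus has dimension at least $3$ less than the vector bundle. So the scheme is a geometrically integral complete intersection. The same then holds for the product over all $M$, and for $\mathfrak Z$. Hence the completed local ring of $Y_0$ is a complete intersection, $\mathfrak Z$ is cut out in it by a regular sequence, and it is a domain. The closed fibre of $Y_0$ is a projective line, so $Y_0$ is connected, and therefore integral.

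For the dimension, we count variables and equations. The completed local rings of $\Fl$ have dimension $1+6n^2d+h$, where $h=\sum_{u\in\Sigma_0}h^0(E_u,\fg)$. Next, $\dim X'=1+3n^2d$. Since $h^0(E^+,\fg)=1$ and $h^0(E^+,\fg(1))=0$, we have
\[
\dim\Sel(\fg)-\dim\Sel^\perp(\fg)=1+Nq+|\Sigma|\bigl(\tfrac12N(N+1)+n\bigr)-h-\tfrac12fN(N-1).
\]
Combining these three numbers gives $\dim Y_0=\delta+1-x$.

(ii) The fixed locus is finite over $\Spec R$, with closed points $0$ and $\infty$. As there are no equations of degree zero, $Z_z$ is the spectrum of the power series ring in the variables of degree zero. In particular it is formally smooth over $X^{\mathrm{ur}}_k$, which gives the last claim. Along $Z_z$, the Jacobian matrix of the $f_\xi$ with respect to the $\mathsf x_M$ has generically full rank: on $\mathfrak Z\cap Z_z$, one of its maximal minors has as initial form a product of maximal minors of the $\mathsf A_M$. So the conormal space in degree $j$ has dimension equal to the number of variables of degree $j$ minus the number of equations of degree $j$. The count in (i), carried out in degree $j$, gives $e_j(z)$.

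(iii) By Krull's theorem it suffices to prove this on $\mathfrak Z$. Let $M^\pm$ be the piece of $\fg_{\pm1}$ containing the traceless matrices. The group $\Theta$ acts on the off-diagonal blocks of the various $\ad\sib^\tau$ by pairwise distinct nontrivial characters. Apply $(\ast)$ over $\widetilde E$. We find that, modulo $\mm^2$, the $k$-span of the elements $(\sigma^\tau(h)-1)_\tau$, for $h\in\prod_m\Gal_{E_2}$, contains $\mathsf x\otimes X$ whenever $\mathsf x$ is a coordinate on $\Sel(M^\pm)$ and $X$ is a traceless matrix in one block of degree $\pm1$ of one factor $\tau$.

These $X$ generate the Lie algebra $\mathfrak{sl}_N^f$. As $p>N$, words in them span $\End(V)$, and also $\prod_\tau\End(\mathfrak{sl}_N)$. Fix coordinates $\mathsf x^\pm$ on $\Sel(M^\pm)$. Choosing bases of words and taking determinants, we obtain a function which vanishes on the exceptional locus and whose $\mm$-adic initial form is a monomial in $\mathsf x^+$ and $\mathsf x^-$. So the tangent cone of the exceptional locus lies in $\{\mathsf x_{M^+}=0\}\cup\{\mathsf x_{M^-}=0\}$. It also lies in the zero locus of the quadratic terms of the $f_\xi$. Degenerating these terms to $\mathsf A_M\mathsf x_M$ as in (i), and using \eqref{excess}, we see that it has dimension at most $\dim\mathfrak Z-3$.

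(iv) The proof of (i), applied to $\mathcal L^w$, shows that the $2n$ functions $b_j^\pm$ at $w$ cut out a subscheme of codimension $2n$. So they form a regular sequence at each closed point.
\end{proof}

For a closed $\Gm$-stable subset $Z$ of $Y$ or of $\Spec\widehat A$, let $\overline Z$ be its image in $\Spec B$. We recall some facts about quotients by $\Gm$. The set $\overline Z$ is closed. For subsets of $\Spec\widehat A$, forming the image commutes with intersections. For irreducible $Z$ we have $\dim\overline Z\leq\dim Z$, with strict inequality if $\Gm$ acts nontrivially on $Z$.

Let $\fp_z\in\Spec B$ be the generic point of $\overline{Z_z}$. Let $\cU\subset\Spec B$ be the complement of the image of the locus in $\Spec\widehat A$ where the conditions in (iii) fail, or where $b_j^+=b_j^-=0$ for some $j$.

\begin{cor}\label{geomB}
\begin{enumerate}
\item[(i)] The set $\overline{Y_0}$ is irreducible of dimension at most $\delta-x$. If $Z\subset\overline{Y(\lambda)}$ is closed, then $\dim Z\leq\dim(Z\cap\overline{Y_0})+x$. If $Z$ lies in the special fibre, one can replace $x$ by $x-1$ in this inequality.
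\item[(ii)] We have $\dim(\overline{Y_0}\setminus\cU)\leq\delta-x-2$ and $\dim(\overline{Y_0}\cap V(I))\leq\delta-x-(t+nf-1)$.
\item[(iii)] In $A\otimes_BB_{\fp_z}$, the ideal generated by the elements of nonzero degree has a set of generators consisting of $e_j(z)$ elements of degree $j$, for $j=\pm1,\pm2$.
\item[(iv)] Over $\cU$, the module $A_1$ defines a line bundle $\cO(1)$, we have $A_j=\cO(j)$, and $B[\Gamma]$ surjects onto the endomorphisms of the vector bundle $\mathcal V=(V\otimes A)_0=\bigoplus_iV_{-i}\otimes\cO(i)$.
\end{enumerate}
\end{cor}

\begin{proof}
The first claim in (i) follows from Proposition \ref{geom}(i). The ring $B'=\Gamma(Y,\cO)^{\Gm}$ is finite over $B$, and $\Spec B'$ maps to $X'$, with closed fibre the image of $Y_0$. The inequality is the fibre dimension inequality for this map.

Every fibre of $Y_0\to\Spec\widehat A$ over a fixed point is projective, so it contains a fixed point if it is nonempty. Thus $\overline{Y_0}\cap V(I)=\overline{Z_0}\cup\overline{Z_\infty}$, and $Z_z$ has codimension $e^++e^-=t+nf$ in $Y_0$. In particular $\Gm$ acts nontrivially on each component of $\{b_j^+=b_j^-=0\}\cap Y_0$. Now (ii) follows from Proposition \ref{geom}.

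At the generic point of $Z_z$, the representation at $v$ is a sum of three nonisomorphic irreducible representations, and $U_v$ distinguishes the first two. So the fibre of $\Fl\to\Spec R^\loc[U_v]$ through this point is a single reduced rational point. This map is proper and schematically dominant, so it is an isomorphism nearby. The same then holds for $Y\to\Spec\widehat A$. As $Y_0\subset Y$ is cut out by functions of degree zero, the conormal spaces of the fixed loci agree. So (iii) follows from Proposition \ref{geom}(ii) and the graded Nakayama lemma.

Finally, $\sigma$ is reducible at any point where $A_1$ or $A_{-1}$ vanishes. Hence $A_1A_{-1}$ is the unit ideal over $\cU$. The surjectivity in (iv) is the degree zero part of Burnside's theorem.
\end{proof}

\section{Patching: Shimura varieties}

Add $n$ hyperbolic planes to the hermitian space defining $\mathbf G$, and let $\mathbf H$ be the unitary group of the result. It has signature $(2n,n)$ at each infinite place, and its Shimura variety has dimension $D$. This variety is of abelian type, and its product with a zero-dimensional Shimura variety is of PEL type, \cite{RSZ}. We use the following results.

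\begin{thm}\label{inputs}
\begin{enumerate}
\item[(i)] Let $\Pi$ be a cuspidal representation of $\mathbf H$ which is cohomological of regular weight. It has an associated polarized Galois representation, which is unramified at the inert places where $\Pi$ is unramified, and is compatible with the local Langlands correspondence at all split places. Suppose that $\Pi_u$, $u\mid p$, has a $Q_u$-ordinary vector fixed by the corresponding parahoric. Then the Galois representation has a flag of type $Q_u$ at $u$. The graded pieces are crystalline, with Hodge--Tate weights and Frobenius polynomials given by the weight and the spherical Hecke eigenvalues of the ordinary part.
\item[(ii)] Let $\ell\neq p$ be an odd prime which splits completely in $E$ and at which the level is hyperspecial. Let $\mm$ be a maximal ideal of the mod $p$ Hecke algebra at $\ell$ whose Satake parameters have no two eigenvalues with ratio $\ell$. Then the mod $p$ cohomology of the Shimura variety, localized at $\mm$, vanishes in degrees $<D$. The cohomology with compact support vanishes in degrees $>D$.
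\item[(iii)] On the $\Pi$-part of the cohomology, each $g\in\Gal_{\widetilde E}$ is killed by its characteristic polynomial on $V$. Here one takes a suitable CM type, and twists $V$ by a fixed product of powers of $\epsilon$ and of the determinants.
\item[(iv)] Every eigensystem in the mod $p$ cohomology of $\GL_a/E$ has an associated semisimple Galois representation. If this is absolutely irreducible, it lifts to the corresponding local factor of the Hecke algebra, modulo an ideal whose nilpotence degree is bounded in terms of $a$ and $E$.
\end{enumerate}
\end{thm}

Part (i) follows from Labesse's base change, \cite[Corollaire 5.3]{Lab}, together with \cite{BC11,Car}. The statement about flags is a local consequence of this, cf.\ \cite[\S3.1]{CN} and \cite{BD}. Part (ii) is the main theorem of \cite{YZ}, which applies as $p>N$. Part (iii) is the Eichler--Shimura relation, \cite{Wu}, combined with \cite{LS} and Chebotarev. Part (iv) is due to Scholze, \cite{Sch15}, cf.\ \cite[\S2.3]{ACC}. Parts (i) and (ii) hold equally for the unitary groups obtained by adding fewer hyperbolic planes. From now on we twist $V$ as in (iii), which does not affect Corollary \ref{geomB}.

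Call a regular dominant weight \emph{generic} if the boundary of the Borel--Serre compactification has no rational cohomology in this weight. This holds outside finitely many affine hyperplanes, even if the weight at $\Sigma_0$ is fixed. Indeed, a boundary stratum contributes only if a subgroup of finite index in $\cO_{E^+}^\times$, embedded in the centre of its Levi, acts trivially on one of Kostant's representations.

We use the following level away from $p$. It is principal of level $\mathfrak n$ at $S$. At $u\in S_\chi$ we take the parahoric of type $(n,n,n)$, and the isotypic part for the Teichm\"uller lift of the character $(\chi,1,(\chi^c)^{-1})\circ\det$. At $T_m$ we take the usual subgroup of the Iwahori, with quotient $\Delta_m=(\Z/p^m)^{Nq}$. Elsewhere the level is hyperspecial.

Let $Q=LN_Q\subset\prod_{u\mid p}\GL_N(E_u)$ be the parabolic of type $(Q_u)_u$. The blocks of $L=L_\Sigma\times L_{\Sigma_0}$ correspond to the graded pieces of the flags. Thus $L_\Sigma=(\GL_2(\Q_p)\times\Q_p^\times)^t$. We identify $G$ with the block at $v$ corresponding to the first step of the flag. Let $L_\Sigma^0\subset L_\Sigma$ and $K\subset L_{\Sigma_0}$ be the standard maximal compact subgroups. Put
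\[
\Delta=\Z_p^{Nq},\qquad\Lambda=\cO[[\Delta\times L_\Sigma^0]],\qquad\text{so that}\quad\dim\Lambda=\delta+t.
\]

For a complex of smooth representations, let $\Ord_Q$ be the derived functor of invariants under a compact open subgroup of $N_Q$, followed by inverting the $U_p$-operators, cf.\ \cite[\S5.2]{ACC} and \cite[\S2.2]{CN}. Apply it to the completed cohomology of $\mathbf H$ with coefficients in $\cO[1/p]/\cO$. We then localize in three ways: at the maximal ideal of $\sib$; at the eigenvalues of the central elements $p$ of the blocks of $L$ given by the admissible flags; and at the eigenvalues of the $U$-operators at $T_m$ given by listing the Frobenius eigenvalues of $\sib_1$, $\sib_2$, $\sib_3$ in this order. We use the same orderings within $\sib_1$ and $\sib_3$ for both choices of $\sib_2$.

Let $\T_m$ be the $\cO$-algebra generated by $U_v$, which acts as $p\in G$, and by the Hecke operators at the split places above rational primes that are unramified in $E$ and prime to $p$ and the level. Starting from an injective resolution of smooth representations of $\mathbf H(\mathbb A_{E^+,f})$, we can represent the localization by a complex $\mathcal I_m$ with strictly commuting actions of $L$, $\Delta_m$ and $\T_m$, whose terms are injective over $\Delta_m\times L_\Sigma^0\times K$. The cohomology of its $\Delta_m$-invariants is independent of $m$, by the usual comparison with hyperspecial level, cf.\ \cite[\S\S5--6]{KT}.

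Following \cite[\S9]{Sch18}, form the smooth ultraproduct
\[
\mathcal I_\infty=\bigcup_J\Bigl(\prod_m\mathcal I_m[J]\Bigr)\big/\mathfrak F,
\]
where $J$ runs through the open ideals of $\Lambda[[K]]$. Let $\cC$ be its Pontryagin dual, in homological degrees. It has commuting actions of $L$, $\Delta$ and $\T=\prod_m\T_m$, and it is perfect over $\Lambda[[K]]$. Doing the same for cohomology with compact support and for the cohomology of the boundary, we get a triangle
\[
\cC^\partial\to\cC\to\cC^\BM\to .
\]
Theorem \ref{inputs}(ii) applies to our prime $\ell$, by Lemma \ref{chi}(i). Hence \emph{$\cC$ is represented by finite projective modules in degrees $\geq D$, and $\cC^\BM$ by finite projective modules in degrees $\leq D$}. Put
\[
\cM=H_D(\cC^\BM).
\]
This is a submodule of a finite projective $\Lambda[[K]]$-module, and
\begin{equation}\label{les}
\cM\twoheadrightarrow H_{D-1}(\cC^\partial),\qquad H_i(\cC^\BM)=H_{i-1}(\cC^\partial)\quad\text{for }i<D.
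\end{equation}
Sending Hecke operators to the coefficients of Frobenius polynomials defines a map $\T\to B$. It is surjective, because the invariants are topologically generated by traces and $U_v$.

We say that an irreducible smooth $\overline\F_p$-representation $\pi$ of $G$ \emph{occurs} in a compact module $\cN$ if it is a subquotient of $\cN^\vee\otimes_\cO\cO^{\mathrm{nr}}$. Let $J_\pi$ be the injective envelope of $\pi$ among smooth torsion $\cO^{\mathrm{nr}}[G]$-modules, and put
\[
h_\pi(\cN)=\Hom_{\cO[G]}(\cN^\vee,J_\pi).
\]
The functor $h_\pi$ is covariant and exact, and commutes with inverse limits. It is nonzero on $\cN$ exactly when $\pi$ occurs in $\cN$.

\section{The boundary}

Let $\mathbf P\subset\mathbf H$ be the maximal parabolic with Levi $\mathbf M=\GL_{n/E}\times\mathbf G$. For $a=1,3$, let $\cN_a$ be the patched complex for $\GL_n/E$ at the eigensystem corresponding to the summand $\sib_a$. It is Borel-ordinary at the places above $\Sigma$, localized at the eigenvalues given by the flags of $\sib_1$ and $\sib_3$, and has infinite level at the places above $\Sigma_0$. \emph{It does not depend on the choice of $\sib_2$.}

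Let $\cM_{\mathbf G}$ be the analogous patched module for $\mathbf G$ at $\sib_2(n)\in\{\rb,\rb'\}$. It is $\cO$-flat. The representation $\pi(\sib_2(n))$ is obtained from $\cM_{\mathbf G}^\vee$ by taking invariants under a finitely generated pro-$p$ group and the kernels of finitely many locally nilpotent operators, all commuting with $G$. These operations do not change the set of irreducible subquotients. So the representations occurring in $\cM_{\mathbf G}$ are exactly the irreducible subquotients of $\pi(\sib_2(n))$.

\begin{prop}\label{boundary}
The complex $\cC^\partial$ is a finite direct sum of copies of $\cC^\partial_1\oplus\cC^\partial_3$, where $\cC^\partial_a$ is an extension, in some order, of two complexes $\cC^\partial_{a,0}$ and $\cC^\partial_{a,\infty}$. These satisfy
\[
H_{D-e+i-q_0}(\cC^\partial_{a,z})^\vee\cong\Ind\bigl((H_i(\cN_a)\widehat\otimes_\cO\cM_{\mathbf G})^\vee\otimes\eta_{a,z}\bigr).
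\]
Here $e$ is one of the numbers $e^\pm(z)$, the induction is from a Borel subgroup of $\GL_2(\Q_p)^t$, and $\eta_{a,z}$ is a character. Neither $e$ nor $\eta_{a,z}$ depends on $\sib_2$. For $z=0$, the group $G$ acts through the factor $H_i(\cN_a)$. For $z=\infty$ it acts through $\cM_{\mathbf G}$, and $\eta:=\eta_{a,\infty}|_G$ is independent of $a$.
\end{prop}

\begin{proof}
First, consider a unitary group obtained from $\mathbf G$ by adding hyperbolic planes. Each mod $p$ eigensystem for this group which satisfies the condition of Theorem \ref{inputs}(ii) has a Galois representation. Indeed, if it occurs in the boundary, this follows by induction and Theorem \ref{inputs}(iv). If it does not, then it occurs only in the middle degree, and so lifts to characteristic zero in a generic weight.

It follows that a stratum with Levi $\GL_{a_1}\times\dots\times\GL_{a_j}\times\mathbf G'$ can contribute only if $\sib$ is a sum of $j$ pairs of conjugate dual representations, of dimensions $a_1,\dots,a_j$, and one further representation. This forces $j=1$ and $a_1=n$, and the pair must be $\sib_1,\sib_3$, in either order. So only $\mathbf P$ contributes, through the two eigensystems for $\mathbf M$ indexed by $a$. The completed cohomology of its stratum is parabolically induced from that of $\mathbf M$, cf.\ \cite[\S3]{NT}, \cite[\S5.4]{ACC} and \cite[\S4.1]{CN}.

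Next we take invariants under the tame level. At $S$, all double cosets contribute the same complex. At $u\in S_\chi$, a double coset distributes the three characters among the three blocks of $\mathbf M$. The central character for $\GL_n/E$ is determined by $\det\sib_a$, so by Lemma \ref{chi}(ii) only one double coset contributes. Its contribution is the twist by $\chi$ or $(\chi^c)^{-1}$ of the cohomology with hyperspecial level at $u$. At $T_m$, the localization also selects one double coset.

At $p$, we use the geometric lemma for ordinary parts, cf.\ \cite{Hau,Hey} and \cite[\S5.3]{ACC}. For a complex $\mathcal D$ of smooth representations of $\mathbf M$, the complex $\Ord_Q\Ind_{\mathbf P}\mathcal D$ has a functorial filtration, indexed by the relative positions $\mathsf w$ of $\mathbf P$ and $Q$, with graded pieces
\[
\Ind_{L\cap\mathbf P^{\mathsf w}}^L\bigl(\Ord_{Q\cap\mathbf M^{\mathsf w}}\mathcal D^{\mathsf w}\otimes\eta_{\mathsf w}\bigr)\bigl[-\dim_{\Q_p}(N_Q\cap N_{\mathbf P}^{\mathsf w})\bigr].
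\]
Here $\eta_{\mathsf w}$ is the character on the top cohomology of $N_Q\cap N_{\mathbf P}^{\mathsf w}$, a product of powers of $\epsilon\circ\det$. This is the filtration by $Q$-orbits on the flag variety. The graded pieces are computed by Shapiro's lemma, since $\Ord_Q$ is the colimit, under corestriction, of the cohomology of the compact open subgroups of $N_Q$.

A position $\mathsf w$ records how many dimensions each block of $L$ takes from each of $\sib_1$, $\sib_2$ and $\sib_3$. The character $\eta_{\mathsf w}$ is trivial on the central elements $p$. By the choice of $k_0$, the eigenvalues of these elements are given, modulo $k_0^\times$, by the corresponding powers of $\zeta$. So at $u\neq v$ only the position of the chosen flag survives the localization. At $\Sigma$, the eigenvalues for $\mathbf G$ are those of the unique flag in $\sib_2$, and this determines the eigenvalues for $\GL_n/E$.

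At $v$, the third block must come from $\sib_3$. The ordinary parts of the forms on $\mathbf G$ vanish for all proper parabolics at $v$, since $\sib_{2,v}$ is irreducible. So the dimensions from $\sib_2$ all lie in the second block, which gives $z=0$, or all in the first, which gives $z=\infty$.

The group $N_Q\cap N_{\mathbf P}^{\mathsf w}$ corresponds to the part of positive degree, or the part of negative degree, of the nilradicals of the $\fq_u$. Its dimension is therefore $3n^2f-(e^\mp+n^2f+q_0)=D-q_0-e^\mp$. For $z=\infty$, the group $G$ is an extreme block of $L$ and the middle block of $\mathbf M$. So it acts on exactly one $n\times n$ block of $N_Q\cap N_{\mathbf P}^{\mathsf w}$, in the same way for $a=1$ and $a=3$. The filtrations are functorial, so they pass to the ultraproduct.
\end{proof}

For $z\in\{0,\infty\}$, let $\mathfrak b_z\subset\T$ be the ideal of elements acting nilpotently on the homology of $\cC^\partial_{1,z}\oplus\cC^\partial_{3,z}$. Put $\mathfrak b=\mathfrak b_0\cap\mathfrak b_\infty$.

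\begin{prop}\label{boundary2}
\begin{enumerate}
\item[(i)] The image of $\mathfrak b$ in $B$ contains $I$. The image of $\mathfrak b_0$ is not contained in $\fp_\infty$, and the image of $\mathfrak b_\infty$ is not contained in $\fp_0$.
\item[(ii)] For each irreducible $k$-representation $\overline\lambda$ of $K$, the homology of $\cC^\partial\otimes^L_K\overline\lambda$ has codimension at least $t+f-1$ over $\Lambda/\varpi$.
\item[(iii)] We have $H_i(\cN_1)\neq0$ for some $i\in[q_0-2n^2d,q_0]$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By Theorem \ref{inputs}(iv), the Hecke operators act on the cohomology of $\mathbf M$ through the traces of a direct sum $\sigma_1\oplus\sigma_2\oplus\sigma_3$, modulo an ideal of bounded nilpotence degree. The ideal $I$ is generated by products of matrix entries along cycles through more than one block. Such a product is the trace of an element of the group algebra, and this trace vanishes on every such direct sum. Approximating the element, for each $m$, by a linear combination of Frobenius elements gives a lift in $\mathfrak b$.

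In the same way, the determinant $d_a\in B$ of the $a$-th diagonal block of $\sigma(g_v)$ has a lift which acts as $\det\sigma_a(g_v)$, up to nilpotents. The operator $U_v$ acts through the centre of $\GL_n/E$ if $z=0$, and through the centre of $\mathbf G$ if $z=\infty$. Central characters match determinants up to powers of $\epsilon$, and $\epsilon(g_v)=1$. So $U_v-d_1$ lifts to $\mathfrak b_0$, and $U_v-d_2$ lifts to $\mathfrak b_\infty$. By Proposition \ref{geom}(ii), we have $U_v=d_2\neq d_1$ at $\fp_\infty$, and $U_v=d_1\neq d_2$ at $\fp_0$.

(ii) Induction from a Borel subgroup of $\GL_2(\Q_p)^t$ raises the codimension by $t$. A fixed subgroup of finite index in $\cO_E^\times$, viewed in the centre of $\GL_n(E)$, acts trivially on the cohomology of $\mathbf M$. Shrinking it, we may assume that its components at $\Sigma_0$ act trivially on $\overline\lambda$. Then its image in the product of $\Delta$ and the diagonal torus of $L_\Sigma^0$ acts trivially on the inducing modules. By Proposition \ref{TW}(i), the closure of this image has rank $f-1$.

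(iii) As $\pi(\rb)\neq0$, there is an automorphic representation of $\mathbf G$ of trivial weight and tame level $\mathfrak n$ which lifts $\rb$ and is ordinary at $\Sigma$. Its base change to $\GL_n/E$ is cuspidal. A twist of it contributes to the rational cohomology of $\GL_n/E$ at the eigensystem of $\sib_1$ in degree $q_0$, and this localized cohomology vanishes in lower degrees, \cite[Theorem 2.4.10]{ACC}.

Take the derived coinvariants of $\cN_1$, twisted by the appropriate character, under a small open subgroup $K'$ at the places above $\Sigma_0$. The result is a perfect complex over a commutative Iwasawa algebra. It has a fibre in characteristic zero whose lowest homology is in degree $q_0$. By Nakayama's lemma, its own $H_{q_0}$ is nonzero. The claim follows, since $K'$ has cohomological dimension $2n^2d$.
\end{proof}

\section{Local-global compatibility}

We recall the results of Pa\v sk\=unas, \cite[\S\S7--8]{Pas}, in the form without fixed central character of \cite[\S\S4 and 6]{CEGGPS2}. Let $\psi,\psi'$ be mod $p$ characters of $\Gal_{\Q_p}$ with $\psi(p)\neq\psi'(p)$. The corresponding block of locally admissible representations of $\GL_2(\Q_p)$ has two irreducible objects, both principal series. Let $P_1,P_2$ be the projective envelopes of their duals.

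The centre of the block is the pseudodeformation ring of $\psi\oplus\psi'$. It acts on algebraic $\GL_2(\Z_p)$-vectors through the crystalline pseudocharacter with the corresponding weights and Hecke polynomial. Over the centre, $\End(P_1\oplus P_2)$ is free on the two projectors and two maps between $P_1$ and $P_2$, whose composites generate the reducibility ideal. A representation in the block with only one of the two constituents is induced from its ordinary part.

We apply this to the $t$ two-dimensional graded pieces, with the twists prescribed by Theorem \ref{inputs}(i). For $J\in\{1,2\}^t$ we get an exact functor
\[
\cW_J=\Hom_{\GL_2(\Q_p)^t}(P_{J_1}\widehat\otimes\cdots\widehat\otimes P_{J_t},-).
\]
A module $\cN$ in the product of these blocks is a quotient of a product of copies of the $\cW_J(\cN)$, compatibly with all commuting actions.

Below, $\lambda$ denotes a lattice in an irreducible algebraic representation of $K$ whose weight is regular dominant for $\mathbf H$. Put $\cM(\lambda)=H_D(\cC^\BM\otimes_K^L\lambda)$, a submodule of a finite projective $\Lambda$-module. The matrix coefficients of these $\lambda$ span a dense subspace of the continuous functions on $K$. To see this, multiply a polynomial by a highest weight matrix coefficient whose weight is deep in the dominant cone and $p$-adically close to zero, and take translates. Hence
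\begin{equation}\label{capture}
\cM\hookrightarrow\prod_\lambda\Hom_\cO(\lambda,\cM(\lambda)).
\end{equation}
The same density argument applies to the generic weights of $L^0_\Sigma\times K$, and to those of $L_\Sigma^0$ when $\lambda$ is fixed.

\begin{prop}\label{LGC}
The following hold for $\cM$ and for all $\cM(\lambda)$.
\begin{enumerate}
\item[(i)] The ring $\T$ acts through $B$. The module lies in the product of the blocks above. The centres of these blocks, the group $\Delta$, and the factors $\Q_p^\times$ of $L_\Sigma$ act through $B$. The module $\cM(\lambda)$ is killed by an ideal with zero locus $\overline{Y(\lambda)}$.
\item[(ii)] The group $\Gamma$ acts, commuting with the other actions, and each $\gamma\in\Gamma$ is killed by its characteristic polynomial on $V$.
\end{enumerate}
Moreover, we have the following.
\begin{enumerate}
\item[(iii)] The ordinary part of $\cM^\vee$ for the $j$-th factor $\GL_2(\Q_p)$ is a sum of two summands, one for each principal series. For some $i$, they are killed by $I^ib_j^+A_{-1}$ and $I^ib_j^-A_1$, in some order.
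\end{enumerate}
\end{prop}

\begin{proof}
Before patching, the analogue of $\cM$ is a submodule of a finite projective module. By density, it embeds into the product of its specializations at generic weights. By independence of weight for ordinary parts, \cite[\S2.2]{CN}, these are lattices in cuspidal cohomology. So (i) and (ii) hold at level $m$ by Theorem \ref{inputs}(i) and (iii), as each classical eigensystem gives an adapted lift with admissible flags. In particular they hold for the interior cohomology, by which we mean the image of $H^D_c\to H^D$.

As $D$ is the lowest degree, $H^D(\mathcal I_\infty)$ is the smooth ultraproduct of the $H^D(\mathcal I_m)$. Let $\cM^!$ be the image of $H_D(\cC)\to\cM$. Its dual is contained in the smooth ultraproduct of the interior cohomologies, so (i) and (ii) hold for $\cM^!$. For the centres of the blocks, we use here that a representation of $\GL_2(\Q_p)$ has bounded length if it is generated by its invariants of a given level and these have bounded cardinality. Now $\cM/\cM^!$ is torsion over the Iwasawa algebra by Proposition \ref{boundary}, and $\cM$ is torsion-free. So an endomorphism of $\cM$ which kills $\cM^!$ is zero. This gives (i) and (ii) for $\cM$, and the same argument applies to $\cM(\lambda)$.

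For (iii), let $Q'\subset Q$ be obtained by refining the $j$-th block. The ordinary part of $H^D(\mathcal I_\infty)$ is the patched $H^D$ for $Q'$. It splits into two summands, according to the $U_p$-eigenvalue. At a classical point of one summand, the corresponding residual character lifts to a subrepresentation of the $j$-th graded piece. So, as above, the interior parts of the two summands are killed by $b_j^+A_{-1}$ and $b_j^-A_1$. Elements of $\mathfrak b$ act nilpotently on the boundary cohomology for $Q$, and hence on that for $Q'$. Now (iii) follows from Proposition \ref{boundary2}(i).
\end{proof}

By (i) and admissibility, $\cM(\lambda)/\mm_B$ has finite length over $L_\Sigma$. Hence each $\cW_J(\cM(\lambda))$ is a finite $B$-module, and similarly $\cW_J(\cM)$ is finite over $B[[K]]$. The irreducible objects in the product of the blocks have dimension $t$ over $\Lambda$, and dividing by an element of $\mm_B$ lowers the dimension by at most one, cf.\ \cite[Appendix A]{GN}. So for each subquotient $\cN$ of $\cM(\lambda)$ stable under $B$ and $L_\Sigma$, we have
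\begin{equation}\label{GK}
\dim_\Lambda\cN\leq\dim B/\Ann(\cN)+t.
\end{equation}

\begin{cor}\label{support}
\begin{enumerate}
\item[(i)] Every associated prime $\mathfrak a$ of $\cW_J(\cM(\lambda))$ has dimension $\delta$, and $V(\mathfrak a)\supset\overline{Y_0}$.
\item[(ii)] The action of $B[\Gamma]$ on $\cW_J(\cM)$ factors through its image in $\End(V)\otimes A$.
\item[(iii)] Let $W=h_\pi(\cW_J(\cM))$, and let $\fp\in\overline{Y_0}$. Then $W\to\varprojlim_i(W/\fp^iW)_\fp$ is injective.
\end{enumerate}
\end{cor}

\begin{proof}
(i) The module $\cM(\lambda)[\mathfrak a]$ is nonzero and torsion-free, so it has dimension $\delta+t$. By \eqref{GK}, $\dim V(\mathfrak a)\geq\delta$. Now apply Corollary \ref{geomB}(i).

(ii) By \eqref{capture}, it suffices to treat the localization of $\cW_J(\cM(\lambda))$ at an associated prime $\mathfrak a$. By (i), this is a finite module over an artinian local $\Q$-algebra, and $\mathfrak a\in\cU$. So $\sigma$ is defined over $B_{\mathfrak a}$. Consider the Zariski closure of the residual image of $\Gamma$ in $\mathrm{PGL}_N^f$. By the definition of $\cU$, its Lie algebra is a sum of some of the factors $\mathfrak{sl}_N$. Each projection has infinite image, as one sees by specializing to $\fp_0$. So the closure is all of $\mathrm{PGL}_N^f$, and Lemma \ref{typic} applies.

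(iii) Let $\cW^{(i)}$ be the kernel of $\cW_J(\cM)\to(\cW_J(\cM)/\fp^i)_\fp$. It is closed and $G$-stable. By (i), each $\cW_J(\cM(\lambda))$ embeds into its completed localization at $\fp$. So $\bigcap_i\cW^{(i)}=0$ by \eqref{capture}. By compactness, $W=\varprojlim_i h_\pi(\cW_J(\cM)/\cW^{(i)})$. The $i$-th term is a quotient of $W/\fp^iW$ on which $B\setminus\fp$ acts injectively.
\end{proof}

\begin{prop}\label{depth}
Let $a\leq t+f-1$. Let $y=(y_1,\dots,y_a)$ be elements of $\T$ mapping into $\mm_B$, such that $\dim(V(y)\cap\overline{Y_0})\leq\delta-x-a$. Then $\Kos(y;\cC^\BM)$ has no homology in degrees $>D$.
\end{prop}

\begin{proof}
By d\'evissage and passage to the limit, it suffices to prove this for the complex $C=\Kos(y;\cC^\BM\otimes_K^L\overline\lambda)$, where $\overline\lambda$ is an irreducible $k$-representation of $K$. Choose $\lambda$ surjecting onto $\overline\lambda$. The homology of $\cC^\BM\otimes^L_K\overline\lambda$ is built from subquotients of the homology of $\cC^\partial\otimes^L_K\overline\lambda$, and from the image of $H_D(\cC\otimes_K^L\overline\lambda)$. This image is a subquotient of $\cM(\lambda)$. Any subquotient of it which is killed by $y$ has dimension at most $\delta-a-1+t$, by Corollary \ref{geomB}(i) and \eqref{GK}. Together with Proposition \ref{boundary2}(ii), this shows that the homology of $C$ has codimension $\geq a$ over $\Lambda/\varpi$.

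Restrict to a uniform open subgroup, so that the Iwasawa algebra is Auslander regular. The complex $C$ is represented by finite free modules in degrees $\leq D+a$. So its dual $C^*$ has cohomology only in degrees $i\leq D+a$, and this has codimension $\geq a$. In the biduality spectral sequence, $\mathrm{Ext}^j(H^i(C^*),-)$ contributes to $H_{i-j}(C)$, and it vanishes unless $j\geq a$.
\end{proof}

\section{Locality}

Put $\kappa=t+6n^2d$. By \eqref{degree} and \eqref{numbers}, we have $e^\pm(z)<\kappa\leq t+f-1$. By Corollary \ref{geomB}(ii) and prime avoidance, there is a sequence of $\kappa$ elements of $I$ whose zero locus meets $\overline{Y_0}$ in dimension $\leq\delta-x-\kappa$. Lift it to a sequence $y$ in $\mathfrak b$, using Proposition \ref{boundary2}(i). By Proposition \ref{depth}, the abutment of the spectral sequence
\begin{equation}\label{ss}
E^2_{i,j}=H_i(y;H_j(\cC^\BM))\Rightarrow H_{i+j}(\Kos(y;\cC^\BM))
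\end{equation}
vanishes for $i+j>D$. We will say that $\pi$ \emph{appears} in a complex if it occurs in the homology in some degree in $[D-\kappa,D-1]$.

\begin{prop}\label{up}
If $\pi$ appears in $\cC^\partial$, then $\pi$ occurs in $\cM$.
\end{prop}

\begin{proof}
Suppose that $h_\pi(\cM)=0$. By \eqref{les}, $h_\pi(H_j(\cC^\BM))\neq0$ for some $j$ with $D-\kappa<j<D$. Take the largest such $j$, and apply $h_\pi$ to \eqref{ss}. As $y$ acts nilpotently, the term $E^2_{\kappa,j}=h_\pi(H_j(\cC^\BM))[y]$ is nonzero. It is a corner term, so it survives. But $\kappa+j>D$.
\end{proof}

The converse holds at each of the two fixed points separately.

\begin{thm}\label{down}
Let $z\in\{0,\infty\}$. If $\pi$ occurs in $\cM$, then $\pi$ appears in $\cC^\partial_{1,z}\oplus\cC^\partial_{3,z}$.
\end{thm}

\begin{proof}
Assume that $\pi$ does not appear in this complex. Put $\fp=\fp_z$ and $W_J=h_\pi(\cW_J(\cM))$. We have to show that $W_J=0$ for all $J$.

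\emph{Step 1: The modules $(W_J)_\fp$ have no higher Koszul homology for $y$.} By Proposition \ref{boundary2}(i), some element of $\T$ whose image is not in $\fp$ kills the homology of the boundary terms at the other fixed point. Together with our assumption, this shows that it kills $h_\pi\cW_J(H_j(\cC^\partial))$ for $D-\kappa\leq j\leq D-1$. Apply the exact functor $h_\pi\cW_J$ to \eqref{ss}. For $i>0$, the term $E^2_{i,D}=H_i(y;W_J)$ does not survive. It has no outgoing differentials, and it receives differentials only from rows $j$ with $D-\kappa+2\leq j<D$. By \eqref{les}, these rows are killed by the same element. Hence $H_i(y;W_J)_\fp=0$.

\emph{Step 2: We have $W_J=H^0(\cU,\mathcal V\otimes\cF_J)$ for a quasicoherent sheaf $\cF_J$ on $\cU$.} By Corollary \ref{geomB}(ii), Proposition \ref{depth} applies to a suitable pair $y'$ of elements vanishing on the complement of $\cU$. For a pair, the terms $E^2_{1,D}$ and $E^2_{2,D}$ of the spectral sequence receive no differentials. So $\cM$, and hence $W_J$, has no higher Koszul homology for $y'$. It follows that $W_J=H^0(\cU,W_J)$. By Corollaries \ref{support}(ii) and \ref{geomB}(iv), $W_J|_{\cU}$ is a module over $\mathcal{E}nd(\mathcal V)$. So it has the form $\mathcal V\otimes\cF_J$.

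\emph{Step 3: The sheaves $\cF_J$ are twists of one another.} Let $J$ and $J'$ differ only in the $j$-th entry. The two maps between $P_1$ and $P_2$ induce maps $\phi:\cF_J\to\cF_{J'}$ and $\phi':\cF_{J'}\to\cF_J$. After scaling by a unit, both composites equal $b_j^+b_j^-$. This element does not vanish identically on $\overline{Y_0}$, by Proposition \ref{geom}(i) and (iv). So $\phi$ and $\phi'$ are injective, by Corollary \ref{support}(i) and \eqref{capture}.

Their cokernels come from the largest subrepresentations of $\cM^\vee$ having only one constituent for the $j$-th factor, and these are induced from their ordinary parts. So Proposition \ref{LGC}(iii) shows, after possibly exchanging $P_1$ and $P_2$ in this factor, that $\phi$ is an isomorphism where $b_j^+\neq0$ and $\phi'$ is an isomorphism where $b_j^-\neq0$. These two open sets cover $\cU$. Hence $\phi/b_j^+$ and $b_j^-\phi'^{-1}$ glue to an isomorphism $\cF_J(1)\cong\cF_{J'}$.

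Thus there is a sheaf $\cF$ such that the $\cF_J$ are the twists $\cF(0),\dots,\cF(t)$, and each of these twists occurs.

\emph{Step 4: Conclusion.} Consider the graded $A$-module $\Phi=\bigoplus_jH^0(\cU,\cF(j))$. The bundle $\mathcal V$ contains $\cO(i)$ as a summand for every $|i|\leq nf$. So $\Phi_j$ is a direct summand of some $W_J$ for every $j\in[-nf,nf+t]$. By \eqref{numbers}, the length of this interval is
\[
t+2nf=(e_1+e_{-1})+2(e_2+e_{-2}).
\]
By Step 1 and Corollary \ref{geomB}(iii), Lemma \ref{window} therefore applies to $\Phi_\fp$. It gives $(\Phi_m)_\fp=I(\Phi_m)_\fp$ for some $m$ in the interval. As $I\subset\fp$, Corollary \ref{support}(iii) shows that $\Phi_m=0$. Since $\cU$ is quasi-affine, this implies $\cF=0$. So all $W_J$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal S_0$ be the set of irreducible representations appearing in $\cC^\partial_{1,0}\oplus\cC^\partial_{3,0}$. The module $\cM_{\mathbf G}$ is nonzero and $\cO$-flat. So by Proposition \ref{boundary}, the set $\mathcal S_0$ is determined by $\cN_1$ and $\cN_3$, and it is the same for both choices of $\sib_2$.

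Let $\mathcal S_\infty$ be the set of irreducible subquotients of $\pi(\sib_2(n))\otimes\eta$. By Proposition \ref{boundary}, only members of $\mathcal S_\infty$ occur in the homology of the $\cC^\partial_{a,\infty}$. By Proposition \ref{boundary2}(iii) and \eqref{numbers}, all of them occur in $H_j(\cC^\partial_{1,\infty})$ for one degree $j\in[D-\kappa+1,D-2]$. We claim that $\mathcal S_0=\mathcal S_\infty$.

Suppose that $\pi\in\mathcal S_0\setminus\mathcal S_\infty$. Then $h_\pi$ kills all homology of the $\cC^\partial_{a,\infty}$, so $\pi$ appears in $\cC^\partial$. By Proposition \ref{up}, it occurs in $\cM$. This contradicts Theorem \ref{down} for $z=\infty$.

Suppose that $\pi\in\mathcal S_\infty\setminus\mathcal S_0$. Then $\pi$ occurs in $H_j(\cC^\partial_{1,\infty})$ but not in $H_{j\pm1}(\cC^\partial_{1,0})$, so it occurs in $H_j(\cC^\partial)$. Again it occurs in $\cM$, and this contradicts Theorem \ref{down} for $z=0$.

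Applying the claim to both choices of $\sib_2$, we see that $\pi(\rb)\otimes\eta$ and $\pi(\rb')\otimes\eta$ both have $\mathcal S_0$ as their set of irreducible subquotients.
\end{proof}

\end{document}
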